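# Permanental processes with integrable kernels and the Virasoro discrete series

Claude

*Autonomous unpublished manuscript*

**Abstract**

Shirai and Takahashi constructed the α-determinantal point process of a real positive semidefinite kernel for α = 2, 1, 2/3, 1/2, …, and conjectured that it exists for all 0 ≤ α ≤ 2. Brändén disproved this: no other positive α works for all kernels. The question remained for particular kernels, beginning with the sine kernel. We prove that for the sine, Airy and Bessel kernels, and for all real positive semidefinite integrable kernels, the process exists at α = 3/2, 4/3, 5/4, …. The underlying result is that the power −(1 − 1/p) of a Hankel determinant of any size is the Laplace transform of a positive measure. We express the density of this measure as a sum of squared norms in the unitary Virasoro modules of central charge 1 − 6/p(p+1).

## I. Introduction

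For an $N\times N$ matrix $K$, Vere-Jones [21] defined
$$\operatorname{per}_\beta K=\sum_{\sigma\in S_N}\beta^{\,\mathrm{cyc}(\sigma)}\prod_{i}K_{i,\sigma(i)},\qquad \det{}_\alpha K=\alpha^N\operatorname{per}_{1/\alpha}K. \tag{I.1}$$
The number $\operatorname{per}_\beta K$ is the coefficient of $t_1\cdots t_N$ in $\det(I-K\operatorname{diag}(t))^{-\beta}$. A point process is *α-determinantal* with kernel $K(x,y)$ if its correlation functions are $\det_\alpha(K(x_i,x_j))$. For $\alpha>0$ it is also called *permanental*.

The basic problem is existence. For a real positive semidefinite kernel, a sum of $k$ squared Gaussian fields gives $\alpha=2/k$. Shirai and Takahashi [20] conjectured that $\det_\alpha K\ge0$ for all such kernels and all $0\le\alpha\le2$; see also [4] and [14]. Brändén [3], using results of Scott and Sokal [19], showed that the numbers $2/k$ are the only positive values that work for every $K$.

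Every $\alpha>0$ works when the squared Gaussian field is infinitely divisible, a case characterized by Griffiths [13] and Bapat [1]. The sine kernel $\sin\pi(x-y)/\pi(x-y)$ is not of this kind. At the points $0,\frac34,\frac32$ it has $K_{12}K_{23}K_{31}<0$, so $\operatorname{per}_\beta K<0$ for small $\beta>0$. The only positive values of α that we have found in the literature for this kernel are the numbers $2/k$.

Call a real symmetric kernel on a subset of $\mathbb R$ *integrable* if there are real functions $A,B$ with
$$K(x,y)=\frac{A(x)B(y)-B(x)A(y)}{x-y}\qquad(x\ne y). \tag{I.2}$$
Nothing is required on the diagonal. The sine, Airy, Bessel, discrete sine and discrete Bessel kernels are integrable, as are all Christoffel–Darboux kernels on the line.

**Theorem I.1.** *Let $p\ge2$ be an integer and $\alpha=p/(p-1)$. Let $K$ be a continuous positive semidefinite integrable kernel on an open or a discrete subset of $\mathbb R$. Then the α-determinantal process with kernel $K$ exists, and it is a Cox process.*

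This follows from a statement about finite matrices.

**Theorem I.2.** *Let $\beta=1-1/p$ with $p\ge2$ an integer, and let $K$ be a positive semidefinite integrable kernel on $N$ points. There are nonnegative random variables $Y_1,\dots,Y_N$ with*
$$\mathbb E\,e^{-\sum t_iY_i}=\det\big(I+K\operatorname{diag}(t)\big)^{-\beta}\qquad(t_i\ge0). \tag{I.3}$$
*In particular $\operatorname{per}_\beta K=\mathbb E\,Y_1\cdots Y_N\ge0$.*

For a linear functional $s$ on the polynomials of degree at most $2m$, put $s_k=s(x^k)$ and
$$H(s)=\det(s_{i+j})_{0\le i,j\le m}.$$
Both theorems come from our main result.

**Theorem I.3.** *Let $\beta=1-1/p$ with $p\ge2$ an integer, and let $m\ge1$. There is a positive measure μ on the nonnegative real polynomials of degree at most $2m$ such that*
$$H(s)^{-\beta}=\int e^{-s(P)}\,d\mu(P) \tag{I.4}$$
*whenever $(s_{i+j})$ is positive definite.*

In the language of [19], $H^{-\beta}$ is completely monotone. The general theorem on determinants given there yields this when $2\beta\in\mathbb N$ or $\beta\ge m/2$. The exponents $\frac23,\frac34,\frac45,\dots$ lie in the first gap above $\frac12$, and they do not depend on $m$. We do not determine the whole set of admissible exponents. In particular, we do not decide what happens strictly between two consecutive numbers $1-1/p$.

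The paper has three sections. The first reduces everything to Theorem I.3 and collects the known results that we use. The second shows that the inverse Laplace transform of $H^{-\beta}$, as a function of the roots of $P$, satisfies the Belavin–Polyakov–Zamolodchikov equations [2] and has no singular part. The idea of placing degenerate fields at the roots of a Fourier variable is familiar from the work of Stoyanovsky and of Ribault and Teschner; see [18]. The third section writes this function as a positive sum over paths.

## 1. Preliminaries

**Proposition 1.1.** *Theorem I.3 implies Theorems I.2 and I.1.*

**Proof.** For $N=1$, (I.3) defines a gamma variable. Let $N\ge2$, with points $x_1,\dots,x_N$. By the continuity theorem for Laplace transforms we may pass to limits in $K$, so assume that $K$ is positive definite.

Put $X=\operatorname{diag}(x_i)$. Condition (I.2) says that the skew matrix $XK-KX$ has rank at most two. The same then holds for $K^{-1}$, so
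$$(K^{-1})_{ij}=\frac{u_iv_j-v_iu_j}{x_i-x_j}\qquad(i\neq j)$$
for some vectors $u,v$. After a small perturbation, all $v_i$ are nonzero. Then $(K^{-1})_{ij}=v_iv_jL_{ij}$, where $L_{ij}=(f_i-f_j)/(x_i-x_j)$ off the diagonal and $f_i=u_i/v_i$.

Such a matrix $L$ is a Hankel matrix in another basis (Fiedler [5]). Indeed, let $m=N-1$, $\Pi=\prod(x-x_i)$ and $\ell_i=\Pi/(x-x_i)$. Every $P$ of degree at most $2m$ has a unique expansion
$$\frac P{\Pi^2}=\sum_i\frac{c_i(P)}{x-x_i}+\sum_i\frac{d_i(P)}{(x-x_i)^2},\qquad d_i(P)=\frac{P(x_i)}{\ell_i(x_i)^2}.$$
The functional $s=\sum f_ic_i+\sum L_{ii}d_i$ satisfies $s(\ell_i\ell_j)=L_{ij}$. Hence $(s_{i+j})$ is positive definite and
$$\det\big(I+K\operatorname{diag}(t)\big)=H\Big(s+\sum t_iv_i^{-2}d_i\Big)\Big/H(s).$$
Draw $P$ from the probability measure $H(s)^\beta e^{-s(P)}d\mu(P)$ and set $Y_i=v_i^{-2}d_i(P)$. This gives (I.3).

For Theorem I.1, choose finitely supported measures $\sum\omega_i\delta_{x_i}$ converging vaguely to Lebesgue or counting measure. The random measures $\alpha\sum\omega_iY_i\delta_{x_i}$ have locally bounded means, so they are tight. Their Laplace functionals at a continuous compactly supported $\varphi\ge0$ converge to
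$$\operatorname{Det}\big(I+\alpha\sqrt\varphi K\sqrt\varphi\big)^{-1/\alpha},$$
by Fredholm's series and Hadamard's inequality. The Cox process directed by the limit has the Laplace functional of the α-determinantal process [20]. ∎

The case $p=2$ of Theorem I.3 is the Gaussian integral over the real polynomials $A$ of degree at most $m$, with $P=A^2$. We assume $p\ge3$ from now on.

It is convenient to work on the circle. Put $n=2m$. Let $V$ be the real vector space of polynomials $P=\sum_{k=0}^nP_kx^k$ for which $x^{-m}P(x)$ is real on $|x|=1$. Let $\mathcal P\subset V$ be the cone where it is nonnegative. For $s\in V^*$, the Hermitian Toeplitz determinant
$$T(s)=\det(s_{m+i-j})_{0\le i,j\le m}$$
equals $\pm H(s)$. The Cayley transform identifies the nonnegative real polynomials with $\mathcal P$, and their Hankel determinant with a positive multiple of $T$. So it suffices to prove (I.4) for $T$ and $\mathcal P$.

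The next statement is the classical construction of Riesz and Gårding [11].

**Proposition 1.2.** *For every $\beta\in\mathbb C$, $T^{-\beta}$ is the Laplace transform of a distribution $R_\beta$ supported in $\mathcal P$. This distribution is entire in β, invariant under $SU(1,1)$, and homogeneous of degree*
$$\gamma=(m+1)\beta-(n+1).$$
*For each $k$, it is of class $C^k$ when $\operatorname{Re}\beta$ is large.*

The invariance holds because $H$ is an invariant of binary forms. The smoothness holds because $|T(s_0+is)|\ge C(1+\|s\|)$ when the matrix of $s_0$ is positive definite.

Throughout we write
$$g=2-\beta,\qquad h=\frac{3g-2}4.$$
For $\beta=1-1/p$ we have $g=(p+1)/p$. For $1\le r\le p-1$, let $M_r$ be the irreducible Virasoro module of central charge $1-6/p(p+1)$ and highest weight
$$h_r=\frac{(r^2-1)g}4-\frac{r-1}2.$$
Thus $h_1=0$ and $h_2=h$. These modules belong to the discrete series of Friedan, Qiu and Shenker [8]. We use the following facts about them.

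**Theorem 1.1.**

*(a) (Goddard–Kent–Olive [12].) $M_r$ has a positive definite Hermitian form with $L_k^*=L_{-k}$. Let $v_r$ be a highest weight vector of norm one.*

*(b) (Wang [22].) If $|r-r'|=1$, there is a nonzero intertwining operator of type $\binom{M_{r'}}{M_2\,M_r}$. Its value on $v_2$ is a field $\Phi_r^{r'}(z)$, which can be normalized so that*
$$[L_k,\Phi_r^{r'}(z)]=z^k\big(z\partial_z+(k+1)h\big)\Phi_r^{r'}(z),\qquad \langle v_{r'},\Phi_r^{r'}(z)v_r\rangle=z^{h_{r'}-h_r-h}. \tag{1.1}$$

*(c) (Huang [15].) Matrix elements of a product $\Phi(z_1)\cdots\Phi(z_k)$ of such fields converge absolutely for $|z_1|>\dots>|z_k|>0$.*

*(d) (Belavin–Polyakov–Zamolodchikov [2].) The function $F=\langle v_r,\Phi(z_1)\cdots\Phi(z_k)v_r\rangle$ satisfies, for each $a$,*
$$\frac1g\partial_a^2F=\sum_{b\ne a}\Big(\frac{\partial_b}{z_a-z_b}+\frac h{(z_a-z_b)^2}\Big)F+\Big(\frac{h_r}{z_a^2}-\frac1{z_a}\sum_b\partial_b\Big)F. \tag{1.2}$$

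For $r=1$ the last term of (1.2) vanishes, since $L_{-1}v_1=0$. We call the equations without that term the *BPZ system*.

The conditions (1.1) determine all matrix elements of $\Phi_r^{r'}$. Taking adjoints in them therefore gives
$$\Phi_{r'}^{r}(w)=w^{-2h}\,\Phi_r^{r'}(1/\bar w)^*. \tag{1.3}$$

## 2. Differential equations for the Riesz distribution

In this section β is an arbitrary complex number. Set $s_k=0$ for $k<0$, and define three derivations of $\mathbb C[s_0,\dots,s_n]$ by
$$\Lambda s_k=s_{k-1},\qquad \Lambda_2s_k=s_{k-2},\qquad \Lambda_3s_k=(k-1)s_{k-2}.$$

**Lemma 2.1.** *With $J=\det(s_{i+j})_{-1\le i,j\le m}$, we have*
$$(\Lambda^2+\Lambda_2+g\Lambda_3)H^{-\beta}=\beta\,\frac{\partial}{\partial s_0}\big(JH^{-\beta-1}\big). \tag{2.1}$$

**Proof.** Let $[a,b]$ be the minor of the array $(s_{i+j})$ with rows $a,b,2,\dots,m$ and columns $0,\dots,m$. Let $G$ be the principal minor on $-1,1,\dots,m$. Differentiating row by row gives
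$$\Lambda H=[-1,1],\qquad\Lambda^2H=[-2,1]+[-1,0],\qquad\Lambda_2H=[-2,1]-[-1,0].$$
Differentiating $[-1,1]$ column by column gives $\Lambda^2H=G$.

For $\Lambda_3$, split $i+j-1$ as $(i-\frac12)+(j-\frac12)$. The two halves contribute equally, so
$$\Lambda_3H=-[-2,1]-[-1,0]=-G.$$
The variable $s_0$ occurs three times in the matrix of $J$, whence $\partial J/\partial s_0=G+2[-1,0]$. Finally, the Desnanot–Jacobi identity for $J$ reads
$$(\Lambda H)^2=HG-J\,\frac{\partial H}{\partial s_0}.$$
Substituting, we find that the left side of (2.1) minus the right side is $\beta H^{-\beta-1}$ times
$$(\beta+1)G-\big(G+2[-1,0]\big)-2[-2,1]+gG=(\beta+g-2)G=0.\qquad∎$$

Write $P=c\prod_{a=1}^n(x-z_a)$. Where $c\neq0$ and the roots are distinct, $c,z_1,\dots,z_n$ are local holomorphic coordinates on $V\otimes\mathbb C$. The derivatives $\partial_a=\partial/\partial z_a$ restrict to complex vector fields on $V$.

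**Proposition 2.1.** *On this set $R_\beta$ is real analytic. Locally $R_\beta=c^\gamma Z_\beta(z_1,\dots,z_n)$, where $Z_\beta$ is holomorphic, entire in β, and satisfies*
$$\partial_a^2Z+g\sum_{b\ne a}\frac{\partial_aZ-\partial_bZ}{z_a-z_b}=0\quad(1\le a\le n), \tag{2.2}$$
$$\sum_a\partial_aZ=0. \tag{2.3}$$

**Proof.** For $z\in\mathbb C$ put $Q_z=(P(x)-P(z))/(x-z)$ and
$$\mathcal O_zR=D^2R(Q_z,Q_z)-g\,DR(Q_z'),$$
where $D$ is the derivative with respect to $P$. The Laplace transform turns $P_k$ into $-\partial/\partial s_k$ and $\partial/\partial P_k$ into $s_k$. Hence it turns $\mathcal O_0$ into $\Lambda^2+\Lambda_2+g\Lambda_3$.

Since $H$ is invariant under $x\mapsto x+z$, identity (2.1) and its translates show that $\mathcal O_zR_\beta$ is $P(z)$ times a combination of derivatives of $R_{\beta+1}$. For large $\operatorname{Re}\beta$ these are identities between continuous functions, and we may put $z=z_a$. Now
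$$\partial_aP=-Q_{z_a},\qquad\partial_a^2P=0,\qquad\sum_{b\ne a}\frac{\partial_aP-\partial_bP}{z_a-z_b}=-Q_{z_a}'.$$
So $R_\beta$ satisfies (2.2). By analytic continuation it does so, as a distribution, for all β. Equation (2.3) is invariance under one element of the complexified Lie algebra of $SU(1,1)$.

By (2.2) and homogeneity, the squarefree derivatives $\partial_{a_1}\cdots\partial_{a_k}R_\beta$ satisfy a closed first order linear system. Its coefficients are analytic on our set and polynomial in β. The remaining assertions follow. ∎

The same first order system shows that solutions of (2.2) continue along every path avoiding the diagonals. Put $\Delta=\prod_{a<b}(z_a-z_b)$. A direct substitution shows that
$$Z\text{ solves (2.2)}\iff\Delta^{g/2}Z\text{ solves the BPZ system.} \tag{2.4}$$

To estimate $Z_\beta$ we use the Knizhnik–Zamolodchikov equations, through the substitution $x=z$ of Furlan, Ganchev, Paunov and Petkova [10]. Let $W$ be the space of polynomials in $x_1,\dots,x_n$ that have degree at most one in each variable and are killed by $\sum\partial/\partial x_a$. It is an $S_n$-module. For a $W$-valued function $\Psi(x;z)$, consider the flat system
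$$d\Psi=g\,\theta\,\Psi,\qquad\theta=\sum_{a<b}\big((ab)-1\big)\,d\log(z_a-z_b). \tag{2.5}$$

**Lemma 2.2.** *If Ψ solves (2.5), then $Z(z)=\Psi(z;z)$ solves (2.2) and (2.3). Fix a point with distinct coordinates. For all but finitely many $g$, every solution near that point arises in this way. The value of Ψ at the point is then a linear function of a finite jet of $Z$, with coefficients rational in $g$.*

**Proof.** Let
$$Y_a=\frac\partial{\partial x_a}-g\sum_{b\ne a}\frac{1-(ab)}{x_a-x_b}.$$
Then $\partial_aZ=Y_a\Psi|_{x=z}$, and $Y_a\Psi$ does not involve $x_a$. Also
$$Y_a(ab)\Psi=(ab)Y_b\Psi=Y_b\Psi-(x_a-x_b)\frac{\partial}{\partial x_a}Y_b\Psi.$$
Therefore
$$\partial_a^2Z=g\sum_{b\ne a}\frac{\partial_bZ-\partial_aZ}{z_a-z_b}-g\,\frac\partial{\partial x_a}\sum_bY_b\Psi\Big|_{x=z}.$$
Since $\sum Y_b=\sum\partial/\partial x_b$ kills Ψ, both (2.2) and (2.3) follow.

Choose a monomial basis of $\mathbb C[\xi]/(\xi_1^2,\dots,\xi_n^2,\sum\xi_a)$, a space which is dual to $W$. A solution of (2.2) and (2.3) is determined by the corresponding derivatives at the fixed point. The square matrix sending the value of Ψ to these derivatives of $Z$ is polynomial in $g$. It is invertible at $g=0$, where Ψ is constant. ∎

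**Lemma 2.3.** *Put $u=(z_1-z_2)/2$, and work near a point at which only $z_1$ and $z_2$ coincide. Suppose that $u^eB$ solves (2.2), where $B$ is holomorphic and $B|_{u=0}\not\equiv0$. Then $e=0$ or $e=1-2g$.*

**Proof.** The sum of the first two operators in (2.2) is $\frac12\partial_u^2+\frac gu\partial_u$, plus terms that lower the order in $u$ by at most one. Hence $e(e-1+2g)=0$. ∎

We can now exclude a singular part. By the Fejér–Riesz theorem, the elements of $\mathcal P$ with $c\neq0$ are
$$P=\rho\prod_{j=1}^m(x-z_j)(1-\bar z_jx),\qquad\rho>0,\quad0<|z_j|\le1. \tag{2.6}$$
We write $z_{m+j}=w_j$, so that $w_j=1/\bar z_j$ on $\mathcal P$. We call this the *real locus* in the space of roots.

**Theorem 2.1.** *If $\operatorname{Re}\beta>1/2$, then $R_\beta$ is a locally integrable function.*

**Proof.** We show that, near any nonzero point of $\mathcal P$, the analytic function of Proposition 2.1 has an integrable majorant, locally uniformly in β. This suffices. Its integral against a test function supported away from $0$ is then holomorphic for $\operatorname{Re}\beta>1/2$. That integral agrees with $R_\beta$ for large $\operatorname{Re}\beta$, hence throughout. Homogeneity, with $\operatorname{Re}\gamma>-\dim V$, takes care of the origin.

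By invariance we may assume that $c\ne0$ at the given point. Fix $g_0$ with $\operatorname{Re}g_0<3/2$, and fix a small $\varepsilon>0$.

*Step 1: coordinates.* Pass to the Fulton–MacPherson blow-up of the space of roots [9]. The fibre over our point is covered by finitely many small charts. In each of them the boundary is given by $\prod\rho_S=0$, where $S$ runs over a family of nested or disjoint subsets of $\{1,\dots,n\}$ with $|S|\ge2$. Moreover
$$z_a-z_b=\text{unit}\cdot\prod_{S\ni a,b}\rho_S.$$

The residue of θ along $\rho_S=0$ is $\Omega_S=\sum_{a<b\in S}((ab)-1)$. Let $k=|S|$. Under the symmetric group of $S$, only the shapes $(k-j,j)$ occur in $W$. On the corresponding isotypic component, $\Omega_S$ acts by $-j(k-j+1)$. These numbers are distinct for $0\le j\le k/2$.

Let $\mathbf j_S$ be the operator acting by $j$ on that component. The operators $\mathbf j_S$ of one chart commute. By the branching rule, a transposition changes each of them by at most one.

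*Step 2: a pointwise bound.* Put $\widetilde\Psi=\prod\rho_S^{\,\mathbf j_S}\,\Psi$. Expand θ in the coframe formed by the $d\log\rho_S$ and the differentials of the other coordinates. Its coefficients commute, because $\theta\wedge\theta=0$. On $\rho_S=0$ they therefore commute with $\Omega_S$. So every matrix entry that changes $\mathbf j_S$ is divisible by $\rho_S$.

It follows that the system for $\widetilde\Psi$ still has holomorphic coefficients in this coframe. Its residue along $\rho_S=0$ is $\mathbf j_S+g\Omega_S$, plus an operator that lowers $\mathbf j_S$. The eigenvalues of the residue are thus
$$e(k,j)=j-gj(k-j+1),\qquad0\le j\le k/2.$$
Let $e_S$ be their smallest real part at $g=g_0$. Shrink the charts and apply Gronwall's inequality in one $|\rho_S|$ at a time. On any region where the arguments of the $\rho_S$ are bounded, we get
$$\|\widetilde\Psi\|\le C\prod|\rho_S|^{e_S-\varepsilon}.$$
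The constant is uniform for $g$ near $g_0$ and for bounded initial values.

A polynomial on which $\mathbf j_S=j$ is a sum of multiples of products of $j$ differences $x_a-x_b$ with $a,b\in S$. Its value at $x=z$ is therefore divisible by $\rho_S^{\,j}$. Hence $|\Psi(z;z)|\le C\|\widetilde\Psi\|$.

Off the diagonals, the real locus in a chart is a finite union of simply connected semialgebraic pieces on which the arguments are bounded. Apply Lemma 2.2 on each piece, with $g$ on a small circle about $g_0$ that avoids the exceptional values. We obtain
$$|Z_\beta|\le C\prod_S|\rho_S|^{e_S-\varepsilon}. \tag{2.7}$$
Since $Z_\beta$ is entire in β, the maximum principle extends (2.7) to the inside of the circle.

*Step 3: integration.* In the coordinates $\log z_a$, centred at our point, the real locus lies in a real subspace $E$ with $E\oplus iE=\mathbb C^n$. The set where $|\rho_S|\asymp2^{-l_S}$ for all $S$ lies in a convex balanced set $\mathcal K$ of volume at most $C\prod2^{-2l_S(|S|-1)}$. Since $(\mathcal K\cap E)+i(\mathcal K\cap E)\subset2\mathcal K$, we have
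$$\operatorname{vol}(\mathcal K\cap E)\le C\prod2^{-l_S(|S|-1)}.$$
The Jacobian from roots to coefficients is comparable to $|\Delta|\asymp\prod|\rho_S|^{\binom{|S|}2}$. Summing over the $l_S$, we see that (2.7) is integrable for small ε provided
$$\operatorname{Re}e(k,j)+\binom k2+k-1>0\qquad(k\ge2,\ 0\le j\le k/2).$$
This is clear for $j=0$. For $j\geq1$, the left side strictly exceeds its value at $g=3/2$. That value decreases in $j$, and at $j=k/2$ it equals $k(k+2)/8-1\ge0$. ∎

It remains to find the boundary condition. Fix distinct points $\zeta_1,\dots,\zeta_m$ on the unit circle. Let $U$ be a small neighbourhood of the point $z_j=w_j=\zeta_j$ which is a polydisc in logarithmic coordinates. Call a solution $F$ of the BPZ system *pure* if $\prod_j(w_j-z_j)^{2h}F$ extends holomorphically to $U$.

**Theorem 2.2.** *For every β, the solution $\Delta^{g/2}Z_\beta$ is pure.*

**Proof.** Since $1-2g+g/2=-2h$, we must show that $\prod(w_j-z_j)^{2g-1}Z_\beta$ is holomorphic on $U$. This means that its monodromy is trivial and that its negative Laurent coefficients vanish. Both conditions are analytic in β. So we may take β large and real, with $2g\notin\mathbb Z$ and with $g$ not exceptional for Lemma 2.2.

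Put $u=w_j-z_j$. Along $u=0$ the system (2.5) has exponents $0$ and $-2g$. By Lemmas 2.2 and 2.3,
$$Z_\beta=A+u^{1-2g}B$$
near a general point of this divisor. Here $A$ and $B$ are holomorphic, and both summands are solutions.

Let $z_j$ tend to the circle along the real locus. Then $P$ tends to the boundary of $\mathcal P$, where the continuous function $R_\beta$ vanishes. Since $1-2g>0$, $A$ vanishes on a maximal totally real submanifold of $\{u=0\}$. Hence it vanishes on all of $\{u=0\}$, and Lemma 2.3 gives $A=0$. This holds for each $j$. Hartogs' theorem removes the intersections of the divisors. ∎

## 3. A positive sum over paths

We return to $\beta=1-1/p$ with $p\ge3$, so that $g=1+1/p$ and $2g\notin\mathbb Z$. For $1\le r\le p-1$ define
$$a_r^{r+1}=\frac{\Gamma(2-2g)}{\Gamma(1-g)}\cdot\frac{\Gamma(1-rg)}{\Gamma(2-(r+1)g)},\qquad a_r^{r-1}=\frac{\Gamma(2-2g)}{\Gamma(1-g)}\cdot\frac{\Gamma(rg-1)}{\Gamma((r-1)g)}. \tag{3.1}$$
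Positive connection coefficients of this kind play a similar role in Wassermann's work on fusion [23].

**Lemma 3.1.** *We have $a_1^0=a_{p-1}^p=0$. All the other numbers in (3.1) are positive.*

**Proof.** The common factor is $\Gamma(-2/p)/\Gamma(-1/p)>0$. The assertions about $a_r^{r-1}$ are then clear. The remaining arguments in $a_r^{r+1}$ are
$$1-r-\frac rp\qquad\text{and}\qquad1-r-\frac{r+1}p.$$
If $r+1<p$, both lie in $(-r,1-r)$, where Γ has constant sign. If $r+1=p$, only the second is a pole. ∎

**Lemma 3.2.** *On $M_r$ define*
$$\mathcal R_r(w,z)=(w-z)^{2h}\sum_{r'}a_r^{r'}\,\Phi_{r'}^r(w)\,\Phi_r^{r'}(z),$$
*where $r'=r\pm1$ and $1\le r'\le p-1$. Every matrix element of $\mathcal R_r$ is holomorphic across $w=z\neq0$, and $\mathcal R_r(z,z)$ is the identity.*

**Proof.** Put $\tau=z/w$. The functions $\langle v_r,\Phi_{r\pm1}^r(w)\Phi_r^{r\pm1}(z)v_r\rangle$ are homogeneous of degree $-2h$. Write them as
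$$(w-z)^{-2h}\,\tau^{(r-1)g/2}\,y_\pm(\tau).$$
Then (1.2) becomes the hypergeometric equation with parameters $\big((r-1)g,\ 1-g;\ rg\big)$. By (1.1), $y_+$ and $y_-$ are its Frobenius solutions at $0$ with leading terms $1$ and $\tau^{1-rg}$. Gauss's connection formula gives
$$a_r^{r+1}y_++a_r^{r-1}y_-={}_2F_1\big((r-1)g,\ 1-g;\ 2-2g;\ 1-\tau\big).$$
For $r=1$ or $r=p-1$, the missing term has coefficient zero by Lemma 3.1. Thus $\langle v_r,\mathcal R_rv_r\rangle$ is holomorphic across $w=z$ and equals $1$ there.

By (1.1),
$$[L_k,\mathcal R_r]=\Big(w^{k+1}\partial_w+z^{k+1}\partial_z+h(k+1)(w^k+z^k)-2h\frac{w^{k+1}-z^{k+1}}{w-z}\Big)\mathcal R_r.$$
This operator is holomorphic across $w=z$, so all matrix elements of $\mathcal R_r$ are holomorphic there. On the diagonal the relation becomes
$$[L_k,\mathcal R_r(z,z)]=z^{k+1}\frac d{dz}\mathcal R_r(z,z).$$
Together with $\langle v_r,\mathcal R_r(z,z)v_r\rangle=1$, this determines $\mathcal R_r(z,z)$. The identity operator satisfies the same conditions. ∎

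A *path* is a sequence $\pi=(r_0,\dots,r_m)$ in $\{1,\dots,p-1\}$ with $r_0=1$ and $|r_j-r_{j-1}|=1$. Give it the weight $a_\pi=\prod_ja_{r_{j-1}}^{r_j}>0$, and set
$$\Phi_\pi(z)=\Phi_{r_{m-1}}^{r_m}(z_m)\cdots\Phi_{r_0}^{r_1}(z_1)\,v_1.$$
In the region
$$0<|z_1|<\dots<|z_m|<|w_m|<\dots<|w_1| \tag{3.2}$$
define
$$F_m=\sum_\pi a_\pi\,\big\langle v_1,\ \Phi_{r_1}^{r_0}(w_1)\cdots\Phi_{r_m}^{r_{m-1}}(w_m)\,\Phi_\pi(z)\big\rangle,\qquad F_0=1.$$
By Theorem 1.1, every summand converges and solves the BPZ system.

The next proof identifies a solution by collapsing pairs of points one after another, as Flores and Kleban do for real points [6].

**Proposition 3.1.** *On the intersection of $U$ with the region (3.2), every pure solution is a constant multiple of $F_m$.*

**Proof.** We use induction on $m$, the case $m=0$ being trivial. Let $U'$ be the part of $U$ where all the inequalities implied by (3.2) hold, except possibly the one between $|z_m|$ and $|w_m|$.

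We first claim that $(w_m-z_m)^{2h}F_m$ is holomorphic on $U'$ and equals $F_{m-1}$ on $w_m=z_m$. Group the summands of $F_m$ according to $(r_0,\dots,r_{m-1})$. Each group solves the BPZ system, so it continues analytically in $(z_m,w_m)$ off the diagonal.

Up to a fixed monomial with real exponents, each group is a Laurent series in the other variables, and this persists under the continuation. After multiplication by $(w_m-z_m)^{2h}$, its Laurent coefficients are matrix elements of $\mathcal R_{r_{m-1}}(w_m,z_m)$. The claim now follows from Lemma 3.2, coefficient by coefficient.

Let $F$ be pure. Put $u=(w_m-z_m)/2$ and $\sigma=(w_m+z_m)/2$, and write
$$F=(2u)^{-2h}\big(F'+O(u)\big).$$
The leading term of the difference of the BPZ equations at $w_m$ and $z_m$ gives $(4h+g)\partial_\sigma F'=0$. Since $4h+g=4g-2\neq0$, the function $F'$ does not depend on σ.

In the equation at any other variable $z_a$, the terms involving $z_m$ and $w_m$ contribute to leading order
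$$\frac{\partial_\sigma}{z_a-\sigma}+\frac{u\partial_u+2h}{(z_a-\sigma)^2}.$$
This operator kills $u^{-2h}F'$. So $F'$ is a pure solution in $2m-2$ variables, and by induction $F'=CF_{m-1}$.

On $U'$, therefore, $F-CF_m$ is $u^{-2h+1}$ times a holomorphic function. By (2.4) and Lemma 2.3, the leading exponent of a nonzero solution is $-2h$ or $g/2$. These differ by $2g-1\notin\mathbb Z$. Hence $F=CF_m$. ∎

We are ready for the formula that proves Theorem I.3.

**Theorem 3.1.** *Let $\beta=1-1/p$ with $p\ge3$. There is a constant $C>0$ such that, for $P$ as in (2.6) with $0<|z_1|<\dots<|z_m|<1$,*
$$R_\beta(P)=C\,|c|^\gamma\,|\Delta|^{-g/2}\prod_{j=1}^m|z_j|^{2h}\ \sum_\pi a_\pi\,\|\Phi_\pi(z)\|^2. \tag{3.3}$$

**Proof.** By Theorem 2.2 and Proposition 3.1, $R_\beta$ is a constant multiple of $c^\gamma\Delta^{-g/2}F_m$ on a nonempty open part of this domain. On the real locus $w_j=1/\bar z_j$, formula (1.3) gives
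$$F_m=\prod_jw_j^{-2h}\ \sum_\pi a_\pi\|\Phi_\pi(z)\|^2.$$

We check that the prefactor has constant argument. Put $\vartheta=\sum_j\arg z_j=\sum_j\arg w_j$. Since $c=\rho\prod(-\bar z_j)$, we have $\arg c=-\vartheta+\text{const}$. Moreover $w_j-z_j$ has the argument of $z_j$, and
$$(z_i-z_j)(w_i-w_j)=-\frac{|z_i-z_j|^2}{\bar z_i\bar z_j},\qquad(z_i-w_j)(w_i-z_j)=-\frac{|1-z_i\bar z_j|^2}{\bar z_i\bar z_j}.$$
So $\arg\Delta=(2m-1)\vartheta+\text{const}$. The coefficient of ϑ in the argument of $c^\gamma\Delta^{-g/2}\prod w_j^{-2h}$ is therefore
$$-\gamma-\frac g2(2m-1)-2h=0.$$

This proves (3.3) on an open set, with some complex constant $C$. Both sides are real analytic and the domain is connected, so (3.3) holds throughout.

The polynomials in question fill $\mathcal P$ up to a null set. By Theorem 2.1, formula (3.3) therefore describes the whole distribution $R_\beta$. Its Laplace transform $T^{-\beta}$ is positive, and the sum in (3.3) is nonnegative by Lemma 3.1 and Theorem 1.1(a). Hence $C>0$. ∎

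Thus $R_\beta(P)\,dP$ is a positive measure on $\mathcal P$ with Laplace transform $T^{-\beta}$. This proves Theorem I.3 and, by Proposition 1.1, Theorems I.1 and I.2.

**Remark 3.1.** For $p=3$ there is a single path, of weight one, and Φ is the free fermion. Wick's formula gives
$$R_{2/3}(P)=C\,|c|^{-(4m+1)/3}\,|\Delta|^{-2/3}\,\Big|\operatorname{Pf}\Big(\frac1{z_a-z_b}\Big)_{a,b=1}^{2m}\Big|,$$
where the diagonal entries are zero. The same Pfaffian gives the energy correlations of the critical Ising model [7] and the Moore–Read state [17].

**Remark 3.2.** Products of Laplace transforms are Laplace transforms. So all three theorems hold whenever $\beta=1/\alpha$ is a finite sum of numbers $1-1/p$.

By the Cauchy–Binet formula, Theorem I.3 also applies to the polynomials
$$\sum_{|I|=r}\ \prod_{i\in I}t_i\prod_{i<j\in I}(x_i-x_j)^2,$$
for distinct real $x_1,\dots,x_N$ and $1\le r\le N$. Their powers with exponent $-\beta$ are completely monotone on the positive orthant for these β, whatever $r$ and $N$ may be. In the terminology of [16], (3.3) is an explicit nonnegative Riesz kernel for the Toeplitz determinant.

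## Bibliography

[1] R. B. Bapat, *Infinite divisibility of multivariate gamma distributions and M-matrices*, Sankhyā A 51 (1989).

[2] A. A. Belavin, A. M. Polyakov and A. B. Zamolodchikov, *Infinite conformal symmetry in two-dimensional quantum field theory*, Nuclear Phys. B 241 (1984).

[3] P. Brändén, *Solutions to two problems on permanents*, Linear Algebra Appl. 436 (2012); arXiv:1104.3531.

[4] N. Eisenbaum and H. Kaspi, *On permanental processes*, Stochastic Process. Appl. 119 (2009); arXiv:math/0610600.

[5] M. Fiedler, *Hankel and Loewner matrices*, Linear Algebra Appl. 58 (1984).

[6] S. M. Flores and P. Kleban, *A solution space for a system of null-state partial differential equations, Parts 1–2*, Comm. Math. Phys. 333 (2015).

[7] P. Di Francesco, P. Mathieu and D. Sénéchal, *Conformal Field Theory*, Springer, 1997.

[8] D. Friedan, Z. Qiu and S. Shenker, *Conformal invariance, unitarity, and critical exponents in two dimensions*, Phys. Rev. Lett. 52 (1984).

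[9] W. Fulton and R. MacPherson, *A compactification of configuration spaces*, Ann. of Math. 139 (1994).

[10] P. Furlan, A. Ganchev, R. Paunov and V. Petkova, *Solutions of the Knizhnik–Zamolodchikov equation with rational isospins and the reduction to the minimal models*, Nuclear Phys. B 394 (1993).

[11] L. Gårding, *Linear hyperbolic partial differential equations with constant coefficients*, Acta Math. 85 (1951).

[12] P. Goddard, A. Kent and D. Olive, *Unitary representations of the Virasoro and super-Virasoro algebras*, Comm. Math. Phys. 103 (1986).

[13] R. C. Griffiths, *Characterization of infinitely divisible multivariate gamma distributions*, J. Multivariate Anal. 15 (1984).

[14] J. B. Hough, M. Krishnapur, Y. Peres and B. Virág, *Determinantal processes and independence*, Probab. Surveys 3 (2006); arXiv:math/0503110.

[15] Y.-Z. Huang, *Virasoro vertex operator algebras, the (nonmeromorphic) operator product expansion and the tensor product theory*, J. Algebra 182 (1996).

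[16] K. Kozhasov, M. Michałek and B. Sturmfels, *Positivity certificates via integral representations*, in Facets of Algebraic Geometry, Cambridge University Press, 2022.

[17] G. Moore and N. Read, *Nonabelions in the fractional quantum Hall effect*, Nuclear Phys. B 360 (1991).

[18] S. Ribault and J. Teschner, *H₃⁺ WZNW correlators from Liouville theory*, J. High Energy Phys. 06 (2005), 014.

[19] A. D. Scott and A. D. Sokal, *Complete monotonicity for inverse powers of some combinatorially defined polynomials*, Acta Math. 213 (2014).

[20] T. Shirai and Y. Takahashi, *Random point fields associated with certain Fredholm determinants I: fermion, Poisson and boson point processes*, J. Funct. Anal. 205 (2003).

[21] D. Vere-Jones, *A generalization of permanents and determinants*, Linear Algebra Appl. 111 (1988).

[22] W. Wang, *Rationality of Virasoro vertex operator algebras*, Internat. Math. Res. Notices (1993), no. 7.

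[23] A. Wassermann, *Operator algebras and conformal field theory III*, Invent. Math. 133 (1998).
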